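\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[dummy]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\so}{\mathfrak{so}}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Equivariant flat connections and fixed points]{Equivariant flat connections and fixed points \\ on the five-dimensional disk}
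\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Finite groups can act smoothly without fixed points on disks of dimension six and higher, and cannot do so in dimension four and lower. We settle the remaining case by showing that every smooth action of a finite group on the $5$-disk has a fixed point. The proof is a mod $2$ count of equivariant flat $SO(3)$ connections on a $4$-manifold obtained from the boundary sphere by surgery. As an application, we obtain fixed point theorems for compact contractible $4$-manifolds and for polynomial actions on $\bR^5$.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finite group acting smoothly on the closed disk $D^n$. By a \emph{fixed point} we mean a point fixed by all of $G$. Such a point exists when $G$ is cyclic, by Brouwer's theorem, and when $G$ has prime power order, by Smith theory. Floyd and Richardson \cite{FR59} discovered that the alternating group $A_5$ acts on a disk of large dimension with no fixed point, and Oliver \cite{Oli75} later determined all finite groups with this property.

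This paper is concerned with the dimensions in which such actions occur. Morimoto \cite{Mor87} constructed a smooth action of $A_5$ on $S^6$ with exactly one fixed point, see also \cite{BM05}. Removing a ball around that point and taking products with intervals gives actions without fixed points on $D^n$ for all $n\ge 6$. In the other direction, Buchdahl, Kwasik and Schultz \cite{BKS90} showed that there is always a fixed point when $n\le 4$. They also proved that $S^5$ has no action with exactly one fixed point, which takes care of the actions on $D^5$ that are orthogonal on the boundary. To our knowledge, the general case $n=5$ has remained open. We resolve it as follows.

\begin{thma}
Let $W$ be a compact smooth $5$-manifold with the integral homology of a point and with simply connected boundary. Then every smooth action of a finite group on $W$ has a fixed point. In particular, the disk $D^n$ admits a smooth action of a finite group without fixed points if and only if $n\ge 6$.
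\end{thma}

The action in Theorem A need not preserve orientation. The theorem cannot be proved by homological methods alone, because it fails without the hypothesis on $\pi_1(\partial W)$: the product of the punctured Poincar\'e homology sphere with $D^2$ carries an action of $A_5$ with no fixed point, see Example \ref{E:poincare}. On the boundary of this example the subgroup $A_4$ has fixed points while $A_5$ has none, a pattern which does not occur for orthogonal actions on $S^4$. Our main step is to show that this pattern is always accompanied by a non-trivial fundamental group.

\begin{thmb}
Let $A_5$ act smoothly on an integral homology $4$-sphere $M$. Suppose that the subgroup $A_4$ has a fixed point and $A_5$ does not. Then there is a non-trivial representation $\pi_1(M)\to SO(3)$. In particular, no such action exists on a homotopy $4$-sphere.
\end{thmb}

In Section \ref{S:disk} we derive Theorem A from Theorem B. We also deduce that a finite group has a fixed point whenever it acts smoothly on a compact contractible $4$-manifold, or by polynomial automorphisms on $\bR^5$.

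Our index computation is in the spirit of the calculation of equivariant $\rho$-invariants and Floer gradings of torus knots by Anvari \cite{Anv16}, which builds on Fintushel and Stern \cite{FS85} and Poudel and Saveliev \cite{PS17}. In that calculation a non-free action is lifted to a flat $SO(3)$ bundle, an equivariant flat cobordism reduces a triangle group to its cyclic subgroups, and the index of an equivariant ASD operator is read off from the fixed point sets. Our argument involves the triangle group $A_4=\langle a,r \mid a^2=r^3=(ar)^3=1\rangle$. An equivariant cobordism changes $M$ into a manifold $N$ in which $A_4$ is no longer an isotropy group and the relation $(ar)^3=1$ is no longer imposed. The equivariant index on $N$ equals one, so the flat connections that satisfy this relation anyway come in pairs, when counted properly. One of them is the product connection, and its partner gives the representation of Theorem B. Since $N$ is closed, the index formula has no $\rho$-invariant terms.

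The closest earlier result is the theorem of Sadofschi Costa \cite{SC20} that every action of $A_5$ on a finite contractible $2$-complex has a fixed point. It was extended to all finite groups by Piterman and Sadofschi Costa \cite{PSC21}, proving a conjecture of Casacuberta and Dicks. We owe to \cite{SC20} the idea of producing a second $SO(3)$ representation from an obvious non-degenerate one by a degree argument. That argument uses a presentation read off from the $2$-complex. A $4$-manifold has cells of higher dimension as well, and the ASD equation takes the place of the presentation. Equivariant instantons were first applied to fixed points on $S^4$ by Furuta \cite{Fur89}, who used a moduli space of charge one to exclude orientation preserving actions with exactly one fixed point.

\section{Preliminaries}
All manifolds and actions in this paper are smooth. The fixed point set of a subgroup $K$, or of an element $g$, in a manifold $Y$ is denoted by $Y^K$ or $Y^g$.

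\subsection{Lifts and flat connections}\label{S:lifts}
Let $N$ be a closed connected oriented Riemannian $4$-manifold on which a finite group $G$ acts effectively by orientation preserving isometries. An injective homomorphism $\iota: G\to SO(3)$ defines a \emph{constant lift} of the action to the bundle $E=N\times\bR^3$,
\[
g\,(x,w)=(gx,\,\iota(g)w).
\]
Let $\cA$ be the affine space of $G$-invariant $SO(3)$ connections on $E$ of class $L^2_3$. It contains the product connection $\theta$. Let $\cG$ be the group of $SO(3)$ gauge transformations of class $L^2_4$ which commute with the lift. We write $\cB=\cA/\cG$ and denote by $\cB^*\subset\cB$ the set of classes of connections whose stabilizer in $\cG$ is trivial.

The usual local theory \cite[Chapter 4]{DK90} applies to invariant connections, as in \cite{FS85} and \cite{Fur89}. The set $\cB^*$ is open in $\cB$ and is a metrizable Hilbert manifold, and the self-dual curvature $F_A^+$ is a smooth section of a Hilbert bundle over it. At a zero $[A]\in\cB^*$ the linearization of this section is Fredholm, with the same kernel and cokernel as the equivariant ASD operator
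\[
\cD_A=d_A^*\oplus d_A^+:\ \Omega^1(N;\so(3))^G\longrightarrow \Omega^0(N;\so(3))^G\oplus\Omega^+(N;\so(3))^G.
\]
Let $\cM\subset\cB$ be the moduli space of solutions of $F^+_A=0$. Since $p_1(E)=0$, the Chern--Weil formula shows that all of these solutions are flat.

The lifts of the elements of $G$ to the universal cover $\widetilde N$ form a group $\Pi$, which fits into an exact sequence
\[
1\longrightarrow \pi_1(N)\longrightarrow \Pi\longrightarrow G\longrightarrow 1.
\]
The stabilizer $\Pi_{\tilde x}$ of a point $\tilde x\in\widetilde N$ maps isomorphically onto the stabilizer $G_x$ of its image. Given an invariant flat connection $A$, the group $\Pi$ acts on the parallel sections over $\widetilde N$. This defines a holonomy representation $\alpha:\Pi\to SO(3)$ up to conjugacy.

\begin{lemma}\label{L:holonomy}
The moduli space $\cM$ is compact, and a point $[A]\in\cM$ is determined by the conjugacy class of its holonomy $\alpha$. The stabilizer of $A$ in $\cG$ is isomorphic to the centralizer of $\alpha(\Pi)$ in $SO(3)$. The restriction of $\alpha$ to any $\Pi_{\tilde x}\cong G_x$ is conjugate to the restriction of $\iota$ to $G_x$.
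\end{lemma}

\begin{proof}
A representation $\alpha:\Pi\to SO(3)$ defines a flat $G$-bundle $E_\alpha=(\widetilde N\times\bR^3)/\pi_1(N)$. If $\alpha$ is the holonomy of $A$, evaluation of parallel sections identifies $E_\alpha$ with $(E,A)$. Isomorphisms of flat $G$-bundles $E_\alpha\to E_\beta$ correspond to elements of $SO(3)$ conjugating $\alpha$ to $\beta$, and $G_x$ acts on the fiber of $E_\alpha$ over $x$ through $\alpha|\Pi_{\tilde x}$. This proves everything except compactness.

Choose a compactly supported smooth function $\psi$ on $\widetilde N$ whose $\Pi$-translates add up to one. For two representations $\alpha$ and $\beta$, the matrix valued function
\[
u(x)=\sum_{h\in\Pi}\;\psi(h^{-1}x)\,\beta(h)\,\alpha(h)^{-1}
\]
satisfies $u(hx)=\beta(h)\,u(x)\,\alpha(h)^{-1}$. It tends to the identity in $C^\infty$ on compact sets as $\beta\to\alpha$. For $\beta$ close to $\alpha$, the orthogonal factor in the polar decomposition of $u$ is therefore an isomorphism of $G$-bundles $E_\alpha\to E_\beta$ which depends continuously on $\beta$. It follows that the set $\cR$ of those $\alpha$ for which $E_\alpha\cong E$ as a $G$-bundle is open and closed in the compact space $\Hom(\Pi,SO(3))$, and that the surjection $\cR\to\cM$ is continuous.
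\end{proof}

\subsection{The index formula}
For $g\in G$ let $\sign(g,N)=\Tr(g|H^+)-\Tr(g|H^-)$ be the $g$-signature, where $H^\pm$ are the spaces of self-dual and anti-self-dual harmonic $2$-forms. It is an invariant of oriented equivariant cobordism \cite{AS68}. For every $A\in\cA$ we have
\begin{equation}\label{E:index}
\ind\cD_A=-\frac{1}{2|G|}\;\sum_{g\in G}\;\Tr\iota(g)\cdot\big(\chi(N^g)+\sign(g,N)\big).
\end{equation}
Indeed, the index does not depend on $A$, so we may take $A=\theta$. The adjoint representation on $\so(3)$ is isomorphic to $\iota$, hence
\[
\ind\cD_\theta=\frac1{|G|}\;\sum_{g\in G}\;\Tr\iota(g)\cdot\big(\Tr(g|H^1)-1-\Tr(g|H^+)\big).
\]
By the Lefschetz formula and Poincar\'e duality,
\[
\chi(N^g)=2-2\Tr(g|H^1)+\Tr(g|H^+)+\Tr(g|H^-),
\]
and \eqref{E:index} follows.

\subsection{A parity lemma}
The moduli space $\cM$ need not be cut out transversely. The following form of the mod $2$ degree argument allows for this.

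\begin{lemma}\label{L:parity}
Let $s$ be a smooth section of a Hilbert bundle over a metrizable Hilbert manifold $B$, whose linearization $Ds$ at every zero is Fredholm of index one. Let $f:B\to\bR$ be smooth, and put
\[
Z=s^{-1}(0)\cap\{f\ge 0\},\qquad Z_0=s^{-1}(0)\cap\{f=0\}.
\]
Suppose that $Z$ is compact and that $df$ is injective on $\ker Ds$ at each point of $Z_0$. Then $Z_0$ consists of an even number of points.
\end{lemma}

\begin{proof}
Since $Z$ is compact, there are smooth sections $e_1,\dots,e_n$ which span the cokernel of $Ds$ at every point of $Z$. The solution set of
\[
s(x)+y_1e_1(x)+\dots+y_ne_n(x)=0,\qquad (x,y)\in B\times\bR^n,
\]
then contains an open neighborhood $Y$ of $Z=Z\times\{0\}$ which is a manifold of dimension $n+1$. Let $\pi:Y\to\bR^n$ be the projection. At a point of $Z_0$ the derivative of $(\pi,f):Y\to\bR^{n+1}$ has kernel $\ker Ds\cap\ker df=0$, so $(\pi,f)$ is a local diffeomorphism there. In particular, $Z_0$ is finite.

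Choose a compact neighborhood $U$ of $Z$ in $Y\cap\{f\ge0\}$. We have $U\cap\pi^{-1}(0)=Z$. By compactness, for all small $y$ the set $U\cap\pi^{-1}(y)$ misses the frontier of $U$ in $Y\cap\{f\ge0\}$, and it meets $\{f=0\}$ only near $Z_0$. If $y$ is also a regular value of $\pi$, then $U\cap\pi^{-1}(y)$ is a compact $1$-manifold whose boundary is in bijection with $Z_0$.
\end{proof}

\subsection{Fixed point sets}\label{S:smith}
We use the following facts from Smith theory, see \cite{Bre72}. Let a $p$-group $P$ act on a compact orientable manifold $Y$. If $Y$ has the mod $p$ homology of a point, so does $Y^P$. If $Y$ has the mod $p$ homology of a sphere, so does $Y^P$, unless it is empty. For odd $p$ the manifold $Y^P$ is orientable. Finally, if $P$ has order $p$, then
\begin{equation}\label{E:smith}
\sum_{i\ge k}\dim H_i(Y^P;\bZ/p)\;\le\;\sum_{i\ge k}\dim H_i(Y;\bZ/p)\quad\text{for all $k$}.
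\end{equation}
Two further results will be needed in Section \ref{S:disk}.

\begin{theorem}[De Michelis \cite{DM89}]\label{T:dm}
The fixed point set of an orientation preserving action of a finite group on an integral homology $4$-sphere is either empty or a sphere.
\end{theorem}

\begin{theorem}[Mecchia and Zimmermann \cite{MZ06}]\label{T:mz}
A finite non-abelian simple group acting effectively on an integral homology $4$-sphere is isomorphic to $A_5$ or $A_6$.
\end{theorem}

\section{Equivariant surgery on homology spheres}\label{S:surgery}
In this section and the next, $G=A_5$ acts on a homology $4$-sphere $M$ as in Theorem B. Since $G$ is simple, the action is effective and orientation preserving.

Let $T\cong A_4$ be the stabilizer of the letter $5$ and $V\subset T$ its normal subgroup of order four. Put
\[
b=(123),\quad j=(12)(45),\quad C=\langle b\rangle,\quad R=\langle b,j\rangle,\quad T'=jTj^{-1}.
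\]
The group $R\cong S_3$ is the normalizer of $C$. The only subgroups strictly between $C$ and $G$ are $T$, $T'$ and $R$, and all three are maximal. All involutions of $G$ are conjugate, and each of them lies in exactly one of the five conjugates of $T$.

\subsection{The singular set}

\begin{lemma}\label{L:singular}
The set $c=M^T$ is a circle. The fixed point set of every element of order two or three is a $2$-sphere. The set $M^R$ is non-empty.
\end{lemma}

\begin{proof}
The only faithful real representation of $T$ of dimension four is $\bR^3\oplus\bR$, where $T$ acts on $\bR^3$ by the rotations of a tetrahedron. This is the tangent representation at a point of $M^T$. Near that point the set $M^V=M^T$ has dimension one, and the elements of order two and three have fixed point sets of dimension two. By Smith theory $M^V$ is a circle and the latter sets are $2$-spheres. Since $T$ fixes an open arc of the circle $M^V$, it fixes all of it.

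Suppose that $M^R$ is empty. Then the spheres $M^C$ and $M^j$ are disjoint. Remove from $M$ a thin open $R$-invariant tubular neighborhood of $M^C$. The result has the homology of a circle by Alexander duality, and $j$ acts on it with fixed point set $M^j\cong S^2$. This contradicts \eqref{E:smith} with $k=2$.
\end{proof}

Since $M^G$ is empty, the fixed point sets of distinct maximal subgroups are disjoint. In particular, the five translates of $c$ are disjoint. Two of them, $c$ and $c'=jc$, lie in the sphere $M^C$, and they cut it into an annulus and two disks. Let $\Delta$ be the disk bounded by $c$. The involution $j$ preserves $M^C$ and interchanges the two disks, so $M^R$ lies in the annulus. Every interior point of $\Delta$ therefore has stabilizer exactly $C$.

\subsection{Surgery on circles}
The normal bundle $\nu$ of $c$ is the tensor product of the representation $\bR^3$ of $T$ with the real line bundle $\Hom_T(\bR^3,\nu)$. This line bundle is trivial because $\nu$ is orientable. Thus $c$ has an invariant neighborhood $S^1\times D^3$ with $T$ acting on the second factor. Replace
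\[
G\times_T(S^1\times D^3)\quad\text{by}\quad G\times_T(D^2\times S^2)
\]
and call the resulting $G$-manifold $M_1$. The group $\pi_1(M_1)$ is a quotient of $\pi_1(M)$, so $H_1(M_1)=0$. We have $\chi(M_1)=2+5\cdot 2=12$, hence $b_2(M_1)=10$.

The set $M_1^C$ is obtained from $M^C$ by surgery along $c$ and $c'$ and consists of three spheres. Let $S$ be the one that comes from $\Delta$. It is the union of a subdisk of $\Delta$ and a disk $D^2\times\{v\}\subset D^2\times S^2$, where $v$ is one of the two points of $S^2$ fixed by $C$. Every point of $S$ has stabilizer $C$, and $jS$ is another component of $M_1^C$. If $gS$ meets $S$, then $g$ normalizes $C$, and hence $g\in C$. So $S$ has twenty translates and they are pairwise disjoint.

\begin{lemma}\label{L:framing}
The sphere $S$ has an invariant neighborhood $S^2\times D^2$ on which $C$ acts by rotating the second factor.
\end{lemma}

\begin{proof}
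The twenty translates of $S$ have the same self-intersection number. If it were non-zero, they would be linearly independent in $H_2(M_1;\bR)=\bR^{10}$. Therefore the normal bundle of $S$ is trivial as an oriented Euclidean plane bundle. The generator of $C$ rotates all its fibers through the same angle, so any trivialization is equivariant.
\end{proof}

\subsection{Surgery on spheres}
Using Lemma \ref{L:framing}, replace
\[
G\times_C(S^2\times D^2)\quad\text{by}\quad G\times_C(D^3\times S^1)
\]
in $M_1$, and call the resulting closed connected oriented $G$-manifold $N$. Let $\Pi$ be the group of lifts to $\widetilde N$, as in Section \ref{S:lifts}.

The $T$-invariant sphere $\{0\}\times S^2\subset D^2\times S^2$ meets the translates of $S$ transversely in the four points of the orbit $Tv$. We choose the tubular neighborhoods so that it meets them in four normal disks. What is left of it is a $T$-invariant sphere with four holes $\sigma\subset N$. Let $\mu$ be the boundary circle of $\sigma$ around $v$. This is a meridian of $S$, and $C$ acts freely on it. Choose a point $x\in\mu$ and write
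\[
\mu=\gamma\cdot b\gamma\cdot b^2\gamma,
\]
where $\gamma$ is an arc from $x$ to $bx$. Lift $\gamma$ to $\widetilde N$ and let $m\in\Pi$ be the lift of $b$ which takes the initial point of the lifted arc to its end point. Then $m^3\in\pi_1(N)$ is represented by $\mu$.

\begin{proposition}\label{P:N}
The manifold $N$ has the following properties.
\begin{enumerate}
\item $\sign(g,N)=0$ for all $g\in G$.
\item $\chi(N)=-28$, while $\chi(N^g)=4$ if $g$ has order two and $\chi(N^g)=2$ if $g$ has order five.
\item The quotient of $\pi_1(N)$ by the normal closure of $m^3$ in $\Pi$ is $\pi_1(M_1)$. In particular, the translates of $\mu$ generate $H_1(N)$.
\item We have $m=ar$, where $r^3=1$ and $a$ is an involution contained in a point stabilizer $\Pi_{\tilde y}\cong S_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The trace of the two surgeries is an oriented equivariant cobordism from $M$ to $N$, and $H^2(M)=0$.

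(2) Each of the twenty surgeries on spheres lowers the Euler characteristic by two, so $\chi(N)=12-40$. An element $g$ of order five has no fixed points in the pieces that were removed or added. Hence $\chi(N^g)=\chi(M^g)$, which equals two by the Lefschetz formula. For an involution $t\in V$, the sphere $M^t$ contains $c$ and misses the other translates of $c$. The first surgery turns it into two spheres, and the second does not affect them. So $N^t$ is a pair of $2$-spheres.

(3) Let $X$ be the exterior of the twenty spheres in $M_1$. By van Kampen's theorem $\pi_1(N)=\pi_1(X)$, and $\pi_1(M_1)$ is obtained from $\pi_1(X)$ by killing the meridians $g\mu$ with $g\in G$. The elements of $\pi_1(N)$ freely homotopic to these meridians are the conjugates of $m^3$ in $\Pi$.

(4) The orbifold $S^2/T$ has cone points of orders $2$, $3$, $3$. Therefore $\sigma/T$ is a disk with cone points of orders $2$ and $3$, and $\gamma$ runs once around its boundary. In the orbifold fundamental group $\bZ/2*\bZ/3$ of this disk, the boundary class is the product of an element of order two and an element of order three, each fixing a point in the universal cover of $\sigma$. Mapping to $\Pi$, we obtain $m=ar$, where $r^3=1$ and $a$ is a lift of an involution $t\in V$ which fixes a point $\tilde z\in\widetilde N$.

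The two spheres of $N^t$ contain the disks $D^2\times\{w\}$ and $D^2\times\{-w\}$, where $\pm w\in S^2$ are the fixed points of $t$. They are thus interchanged by the other involutions of $V$. Since $t$ is conjugate to $j$, Lemma \ref{L:singular} provides a point of $M^t$ whose stabilizer is conjugate to $R$. This point is not affected by the surgeries. So one of the two spheres, and hence each of them, contains a point with stabilizer isomorphic to $S_3$. Join the image of $\tilde z$ to such a point by a path in $N^t$, and lift it to a path from $\tilde z$ to a point $\tilde y$. The element $a$ fixes the lifted path pointwise, so $a\in\Pi_{\tilde y}$.
\end{proof}

\section{Calculations for the moduli space}\label{S:moduli}
We now prove Theorem B. Fix an invariant metric on $N$ and an isomorphism $\iota$ of $G$ with the rotation group of an icosahedron, and form the moduli space $\cM$ of Section \ref{S:lifts}.

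\begin{lemma}\label{L:index}
The equivariant ASD operator on $N$ has index one.
\end{lemma}

\begin{proof}
The character of $\iota$ equals $3$ at the identity, $-1$ at the $15$ involutions, $0$ at the $20$ elements of order three, and $(1\pm\sqrt5)/2$ on the two classes of $12$ elements of order five. Formula \eqref{E:index} and Proposition \ref{P:N} give
\[
\ind\cD_A=-\frac1{120}\,\big(3\cdot(-28)-15\cdot 4+12\cdot 2\big)=1.\qedhere
\]
\end{proof}

For $A\in\cA$ let $P_A:E_x\to E_{bx}$ be the parallel transport along $\gamma$, and put
\[
f(A)=\Tr\big(\iota(b)^{-1}P_A\big).
\]
This is a smooth $\cG$-invariant function, and $f(\theta)=0$. If $A$ is flat with holonomy $\alpha$, then $\iota(b)^{-1}P_A$ is conjugate to $\alpha(m)^{-1}$, so that $f(A)=\Tr\alpha(m)$. The next lemma shows that the connections with non-trivial stabilizer stay away from the region $f\ge0$.

\begin{lemma}\label{L:reducible}
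If $[A]\in\cM$ does not lie in $\cB^*$, then $f(A)=-1$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:holonomy}, the group $\alpha(\Pi)$ commutes with a non-trivial rotation. It therefore preserves the axis $\ell$ of that rotation and acts on it by a character $\varepsilon:\Pi\to\{\pm1\}$. Write $m=ar$ as in Proposition \ref{P:N}. We have $\varepsilon(r)=1$ because $r^3=1$. If $\varepsilon(a)=1$, then $\varepsilon$ is trivial on $\Pi_{\tilde y}\cong S_3$, and $\alpha$ maps this group into the abelian group of rotations about $\ell$. This is impossible because $\alpha$ is injective on $\Pi_{\tilde y}$ by Lemma \ref{L:holonomy}. Hence $\varepsilon(m)=\varepsilon(a)=-1$. A rotation with eigenvalue $-1$ has trace $-1$.
\end{proof}

\begin{lemma}\label{L:regular}
The derivative of $f$ at $\theta$ is injective on $\ker\cD_\theta$.
\end{lemma}

\begin{proof}
Identify $\so(3)$ with $\bR^3$ by means of the cross product. An element $\xi\in\ker\cD_\theta$ is then a harmonic $1$-form with values in $\bR^3$ such that $g^*\xi=\iota(g)\xi$ for all $g\in G$. Put $w=\int_\gamma\xi$ and let $e$ be a unit vector on the axis of $\iota(b)$. The parallel transport of $\theta+s\xi$ along $\gamma$ is $1-s\,(w\times\cdot)+O(s^2)$. Since $\iota(b)$ is a rotation through $2\pi/3$, we obtain
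\[
df(\xi)=-\Tr\big(\iota(b)^{-1}\circ(w\times\cdot)\big)=\pm\sqrt3\;\langle w,e\rangle.
\]
On the other hand,
\[
\int_\mu\xi=\big(1+\iota(b)+\iota(b)^2\big)\,w=3\,\langle w,e\rangle\,e.
\]
If $df(\xi)=0$, then $\xi$ has zero period over $\mu$ and, by equivariance, over all translates of $\mu$. These generate $H_1(N)$ by Proposition \ref{P:N}, so the harmonic form $\xi$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that every representation $\pi_1(M)\to SO(3)$ is trivial. The same is then true of the quotient $\pi_1(M_1)$. We claim that
\begin{equation}\label{E:level}
\cM\cap\{f=0\}=\{[\theta]\}.
\end{equation}
Let $[A]\in\cM$ have holonomy $\alpha$ and satisfy $f(A)=0$. A rotation with trace zero has order three, so $\alpha(m^3)=1$. By Proposition \ref{P:N}, the restriction of $\alpha$ to $\pi_1(N)$ factors through $\pi_1(M_1)$ and is therefore trivial. Thus $\alpha$ descends to a representation $\bar\alpha:G\to SO(3)$. Up to conjugacy there are three such representations, the trivial one and two icosahedral ones, and they are distinguished by the trace of any given element $g$ of order five. The set $N^g$ is non-empty because $\chi(N^g)=2$. By Lemma \ref{L:holonomy} we have $\Tr\bar\alpha(g)=\Tr\iota(g)$, so $\bar\alpha$ is conjugate to $\iota$. This means that $A$ and $\theta$ have conjugate holonomy, which proves \eqref{E:level}.

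The set $\cM\cap\{f\ge0\}$ is compact by Lemma \ref{L:holonomy} and lies in $\cB^*$ by Lemma \ref{L:reducible}. Together with Lemmas \ref{L:index} and \ref{L:regular}, this verifies the hypotheses of Lemma \ref{L:parity} for the section $F^+$ over $\cB^*$ and the function $f$. So $\cM\cap\{f=0\}$ has an even number of points, contrary to \eqref{E:level}.
\end{proof}

\begin{example}\label{E:poincare}
Let $I\subset SO(3)$ be the icosahedral group. It acts by left multiplication on the Poincar\'e homology sphere $\Sigma=SO(3)/I$. Since $I$ is its own normalizer, the identity coset is the only fixed point. The normalizer of $T\subset I$ in $SO(3)$ is an octahedral group, so $T$ has a second fixed point. Let $\Sigma_0$ be the complement of a small invariant ball around the identity coset. Then $W=\Sigma_0\times D^2$ is an acyclic $5$-manifold on which $I\cong A_5$ acts without fixed points, and $M=\partial W$ satisfies the hypotheses of Theorem B. The group $\pi_1(M)$ is the binary icosahedral group $I^*$, and the group of lifts to $\widetilde M$ is $(I^*\times I^*)/\pm(1,1)$. One of its two projections to $I$ is the holonomy of the product connection. The other one is non-trivial on $\pi_1(M)$, as Theorem B requires.
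\end{example}

\section{On group actions on the five-disk}\label{S:disk}
Let $W$ be as in Theorem A and let $G$ be any finite group acting on it. We may assume that the action is effective. It is then effective on the simply connected homology sphere $M=\partial W$ as well. The reduction to Theorem B uses Smith theory in the manner of \cite{BKS90} and \cite{MZ06}.

Call a subgroup $K\subset G$ \emph{pinned} if exactly one component of $W^K$ is a disk of dimension at most two. The normalizer of a pinned subgroup acts on this disk and so has a fixed point. To prove Theorem A it is therefore enough to find a pinned normal subgroup. If $P\subset G$ is a $p$-group, then $W^P$ is a compact orientable manifold with the mod $p$ homology of a point. Hence $P$ is pinned as soon as $\dim W^P\le2$.

\subsection{Simple subgroups}

\begin{lemma}\label{L:A5}
Every subgroup $H\cong A_5$ of $G$ is pinned. If an element of order three in $H$ has a $1$-dimensional fixed point set, then $W^H$ is a single point.
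\end{lemma}

\begin{proof}
We use the notation of Section \ref{S:surgery} for the subgroups of $H$. The three involutions of $V$ are conjugate and have connected fixed point sets. The three non-trivial characters of $V$ thus occur with equal multiplicities in the tangent representation at a point of $W^V$. This multiplicity must be one, so $W^V$ is a $2$-disk. The group $T/V\cong\bZ/3$ acts on this disk either as a rotation or trivially.

In the first case $W^T$ is a single point $x$. The tangent representation of $T$ at $x$ is the sum of the irreducible representations of dimensions three and two, so $W^C$ is an arc through $x$. The involution $j$ fixes some point of this arc. The normal representation of $R\cong S_3$ at that point has no $C$-fixed vectors, so it is the sum of two copies of the standard plane, and $j$ acts on it with determinant one. Since $H$ preserves the orientation of $W$, the involution $j$ preserves the orientation of the arc and hence fixes it pointwise. Thus $x$ is fixed by $\langle T,j\rangle=H$, and $W^H=\{x\}$.

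In the second case $W^T=W^V$ is a $2$-disk, and in particular $\dim W^C\ge2$. The set $M^T$ is non-empty, so $M^H$ is non-empty by Theorem B. At any point of $W^H$, the tangent representation of $H$ is faithful and has a $2$-dimensional $T$-fixed subspace. The irreducible representation of dimension five has no $T$-fixed vectors. Hence the tangent representation is the sum of an irreducible representation of dimension three or four and a trivial one, and every component of $W^H$ has dimension two or one. A component of dimension two is the whole disk $W^T$. If there is no such component, then $W^H$ is a compact $1$-manifold. Its boundary $M^H$ consists of two points by Theorem \ref{T:dm}, so exactly one of its components is an arc.
\end{proof}

\begin{lemma}\label{L:A6}
Every subgroup $K\cong A_6$ of $G$ is pinned.
\end{lemma}

\begin{proof}
Let $P\cong(\bZ/3)^2$ be a Sylow subgroup of $K$. Its tangent representation at a fixed point is the sum of a trivial line and two rotation planes with different kernels. So $W^P$ is an arc, and $W^C=W^P$ for a subgroup $C\subset P$ of order three other than these two kernels. Every element of order three in $A_6$ is a $3$-cycle up to an automorphism, so $C$ lies in a maximal subgroup $H\cong A_5$ of $K$. By Lemma \ref{L:A5}, the set $W^H$ is a single point. This point lies in $W^C=W^P$ and is therefore fixed by $\langle H,P\rangle=K$.
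\end{proof}

\subsection{Proof of Theorem A}
Let $G^+\subset G$ be the orientation preserving subgroup. If it is trivial, then $|G|\le2$ and Smith theory gives a fixed point. Otherwise choose a minimal normal subgroup $K$ of $G$ contained in $G^+$.

Suppose first that $K$ is non-abelian. By Theorem \ref{T:mz} it is a product $K_1\times\dots\times K_k$ of copies of $A_5$ or $A_6$, and $K_1$ is pinned by the two lemmas above. If $k\ge2$, then $K_1\times K_2$ normalizes $K_1$ and so has a fixed point. This is impossible, because a faithful representation of $A_5\times A_5$ has dimension at least six. Hence $K=K_1$ is a pinned normal subgroup.

Suppose now that $K$ is abelian, and so a $p$-group. Since it preserves orientation, $\dim W^K\le3$. If $\dim W^K\le2$ then $K$ is pinned, so we may assume that $Y=W^K$ has dimension three. It is orientable and has the mod $p$ homology of a point, hence $\chi(Y)=1$ and $\partial Y=S^2$.

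Let $G_1$ be the subgroup of $G$ preserving the orientations of both $W$ and $Y$, and let $G_0\supset K$ be the kernel of the action of $G_1$ on $Y$. Both are normal in $G$, and $G/G_1$ is a $2$-group. An element of $G_0$ rotates all the oriented normal planes of $Y$ through one angle and is determined by that angle. Conjugation by $G_1$ preserves the angle, so $G_0$ is central in $G_1$. The quotient $\overline G=G_1/G_0$ acts effectively on $\partial Y=S^2$ preserving orientation, and is therefore conjugate to a subgroup of $SO(3)$. There are four cases.

\medskip\noindent\textbf{Case 1.}\; The group $\overline G$ is trivial. Then $G$ acts on $Y$ through a $2$-group, and it has a fixed point because $\chi(Y)$ is odd.

\medskip\noindent\textbf{Case 2.}\; The group $\overline G$ is non-trivial cyclic, or dihedral of order at least six. It has a non-trivial characteristic cyclic subgroup, whose preimage $L\subset G_1$ is normal in $G$. The set $W^L=Y^L$ is the fixed point set of a non-trivial orientation preserving periodic map of $Y$. It is thus a compact $1$-manifold, and its boundary consists of the two poles of a rotation of $S^2$. So $L$ is pinned.

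\medskip\noindent\textbf{Case 3.}\; The group $\overline G$ is $(\bZ/2)^2$, $A_4$ or $S_4$. It has a characteristic subgroup $(\bZ/2)^2$, whose preimage in $G_1$ is nilpotent. The Sylow $2$-subgroup $Q$ of this preimage is normal in $G$ and is not cyclic. It cannot embed in $SO(2)$, so $\dim W^Q\le2$ and $Q$ is pinned.

\medskip\noindent\textbf{Case 4.}\; The group $\overline G$ is $A_5$. The commutator subgroup $H$ of $G_1$ is normal in $G$ and is a perfect central extension of $A_5$. It is therefore $A_5$ or the binary icosahedral group. In the latter case the central involution $z$ of $H$ lies in $G_0$, so that $W^z=Y$, and it generates the center of a quaternion subgroup $Q_8\subset H$. At a fixed point of $Q_8$ the $(-1)$-eigenspace of $z$ would be a quaternionic vector space of real dimension two, which is absurd. Hence $H\cong A_5$, and $H$ is pinned by Lemma \ref{L:A5}.

\medskip
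This proves the first assertion of Theorem A. An action on $D^n$ with $n\le5$ gives one on $D^n\times D^{5-n}$, trivial on the second factor, and so has a fixed point. For $n\ge6$ there are actions without fixed points by \cite{Mor87}, as explained in the introduction. \qed

\subsection{Applications}

\begin{corollary}
Every smooth action of a finite group on a compact contractible $4$-manifold has a fixed point.
\end{corollary}

\begin{proof}
Let $X$ be such a manifold. The boundary of $X\times[0,1]$ is the double of $X$, which is simply connected. Round the corners equivariantly and apply Theorem A.
\end{proof}

\begin{corollary}
Every finite group of polynomial automorphisms of $\bR^5$ has a fixed point.
\end{corollary}

\begin{proof}
The invariant polynomial $\phi(x)=\sum_{g\in G}|gx|^2$ is proper and has finitely many critical values. For large $\lambda$, the set $W=\{\phi\le \lambda\}$ is thus a compact invariant manifold, and $\{\phi\ge \lambda\}$ is diffeomorphic to $\partial W\times[0,\infty)$. It follows that $W$ is contractible. Its boundary is simply connected because $\bR^5$ is simply connected at infinity, so Theorem A applies.
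\end{proof}

\begin{remark}
The hypothesis on $\partial W$ entered only through Theorem B, so Theorem A holds whenever $\pi_1(\partial W)$ has no non-trivial $SO(3)$ representation. Both smoothness and compactness were used in an essential way. The argument does not apply to topological actions on $D^5$, and it does not decide whether every smooth action of a finite group on $\bR^4$ or $\bR^5$ has a fixed point.
\end{remark}

\end{document}
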